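\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\D{\partial}
\def\eps{\epsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cF{\mathcal F}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cV{\mathcal V}
\def\err{\mathfrak e}
\def\tO{\widetilde O}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arcsinh}{arcsinh}
\DeclareMathOperator{\supp}{supp}

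\begin{document}

\title[Non-uniqueness for SQG fronts]{Non-uniqueness above scaling for the surface quasi-geostrophic front equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The surface quasi-geostrophic (SQG) front equation is locally well-posed in $H^s(\R)$ for $s>2$, while its scaling exponent is $\frac32$. We show that the local theory cannot be extended down to scaling. For every $s<\frac74$ and $\beta<\frac12$, there are arbitrarily small data which launch two different classical solutions in $C_t(H^s\cap C^{1,\beta})$, both of them strong limits of smooth solutions. The construction uses an infinite chain of modulationally unstable wave packets, each of which sets off the next through its far field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The surface quasi-geostrophic (SQG) equation
\begin{equation}\label{rawSQG}
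\theta_t+u\cdot\nabla\theta=0,\qquad u=(-\Delta)^{-\frac12}\nabla^\perp\theta
\end{equation}
governs the temperature on the boundary of a rapidly rotating stratified fluid. Since $u$ is no smoother than $\theta$, uniqueness becomes delicate as soon as $\theta$ has a jump. The simplest solutions with a jump are fronts, for which $\theta$ is constant on either side of a graph $y=\varphi(t,x)$. As shown by Hunter-Shu \cite{HS} and Hunter-Shu-Zhang \cite{HSZ1}, the graph evolves by
\begin{equation}\label{SQG}
\varphi_t-2\log|D|\varphi_x=\int\Big(\frac1{|y|}-\frac1{\sqrt{y^2+(\Delta_y\varphi)^2}}\Big)\Delta_y\varphi_x\,dy,
\end{equation}
where $\Delta_yf(x)=f(x+y)-f(x)$. If $\varphi$ is a solution, then so is
\begin{equation}\label{scaling}
\varphi^{[\lambda]}(t,x)=\lambda\,\varphi\Big(\frac t\lambda,\ x_0+\frac{x-2t\log\lambda}{\lambda}\Big),
\end{equation}
so the critical norms are those of $\dot H^{3/2}$ and $\dot W^{1,\infty}$.

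Local existence for smooth periodic fronts goes back to Rodrigo \cite{Rod}. For bounded patches, existence is due to Gancedo \cite{Gan} and uniqueness to C\'ordoba-C\'ordoba-Gancedo \cite{CCG}. The regularity was lowered to $H^{2+}$ by Gancedo-Nguyen-Patel \cite{GNP}, and recently to $H^2$ by Chen-Sun \cite{CS}. For \eqref{SQG} on the line, Hunter-Shu-Zhang \cite{HSZ2} obtained local solutions, as well as global ones for small, smooth and localized data. Ai-Avadanei proved local well-posedness for $s>\frac52$ in \cite{AA1} and for $s>2$ in \cite{AA2}; see also \cite{AA3}. The result of \cite{AA2} rests on energy estimates, for both \eqref{SQG} and its linearization, with growth rate
\begin{equation}\label{B}
B^2,\qquad B=\|\varphi_x\|_{C^{\frac12+}}.
\end{equation}
It leaves half a derivative between the local theory and scaling.

The known negative results are of a different kind. Kiselev-Luo \cite{KL} proved loss of H\"older and $W^{2,p}$ regularity for generalized SQG patches. For \eqref{rawSQG}, convex integration produces non-unique weak solutions far below the class of bounded $\theta$ \cite{BSV,BJN}. Vishik's instability method \cite{Vis} gives non-uniqueness in the presence of a force \cite{CFMS}. We know of no earlier example of non-uniqueness for a sharp front.

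In this article we show that at least half of the gap cannot be closed. More precisely:
\begin{itemize}
\item uniqueness for \eqref{SQG} fails in $H^s$ for all $s<\frac74$, up to a quarter of a derivative above scaling, and
\item it fails in $C^{1,\beta}$ for all $\beta<\frac12$, up to the exponent which appears in \eqref{B}.
\end{itemize}

\subsection{Main results}

Our theorem is the following.

\begin{theorem}\label{t:main}
Let $\frac32<s<\frac74$, $0<\beta<\frac12$ and $m\geq3$. There is a ball about the origin in $H^s(\R)$ which contains a dense set of data $\varphi_0\in C^\infty(\R)$ with the following property. For some $T>0$, equation \eqref{SQG} has two classical solutions
\[
\varphi,\tilde\varphi\in C\big([0,T];H^s(\R)\cap C^{1,\beta}(\R)\cap C^m_{loc}(\R)\big)
\]
such that
\[
\varphi(0)=\tilde\varphi(0)=\varphi_0,\qquad \varphi(t)\neq\tilde\varphi(t)\quad\text{for every }t\in(0,T].
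\]
Each of them is a limit in the above space of solutions in $C([0,T];H^\infty)$, and conserves the mass and the Hamiltonian. The data may be taken arbitrarily small in $H^s\cap C^{1,\beta}$.
\end{theorem}

In particular, for $s<\frac74$ the solution map has no extension which is continuous from $H^s$ into distributions, however small the data and however short the time. Also, two smooth solutions which stay bounded in $H^s\cap C^{1,\beta}$ may start arbitrarily close and end a fixed distance apart. In this sense the exponent $\frac12$ in \eqref{B} is optimal for stability.

\begin{remark}
Our solutions decay at infinity and are regular on every compact set. Their limited uniform regularity is caused by wave packets located further and further out. The proof uses this separation, and so does not cover periodic fronts or bounded patches. We make no claim about the range $\frac74\leq s\leq2$.
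\end{remark}

The exponents come from the modulational instability of Benjamin-Feir \cite{BF}. The envelope of a wave with frequency $\lambda$ and slope $\eps$ obeys a focusing cubic Schr\"odinger equation (NLS); see \cite{HS} for the NLS approximation for fronts. If the wave is wider than $(\lambda\eps)^{-1}$, it is unstable at the rate $\lambda\eps^2$. For $\eps=\lambda^{-\frac12+}$ this rate is large, although the packet has size $\lambda^{s-\frac74+}$ in $H^s$ and $\lambda^{\beta-\frac12+}$ in $C^{1,\beta}$.

We place such packets, with frequencies $\lambda_n\to\infty$, at points $R_n\to\infty$. We tune them so that in the solution $\varphi$ no instability develops, and then use three facts.
\begin{enumerate}
\item If the instability of packet $n+1$ does develop, its center of mass is displaced. By the conservation laws the displacement has a sign, whatever the later dynamics of the packet may be.
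\item The displacement changes the strain felt by packet $n$. Modulo the symmetries of \eqref{SQG}, this acts as a very small linear gain.
\item A small gain of one sign destroys the tuning of packet $n$, whose instability then develops.
\end{enumerate}
The times needed for these steps are summable, so the chain can start from $n=\infty$. This gives $\tilde\varphi$.

The closest precedents for this scheme are the lacunary inverse cascades for the Navier-Stokes equations of Coiculescu-Palasek \cite{CP} and Cheskidov-Dai-Palasek \cite{CDP}; see also \cite{HQSZ}. Those take place at critical or supercritical regularity. Modulated waves were used by Kenig-Ponce-Vega \cite{KPV} and Christ-Colliander-Tao \cite{CCT} to disprove uniform continuity of dispersive flows above scaling. We also use corrected energies as in \cite{CKSTT,HITW}, and a Sobolev index decreasing in time as in \cite{HS}. The tuning is a Lyapunov-Perron argument, and (3) is a computation of Melnikov type.

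\subsection{Outline of the paper}

Section~\ref{s:notation} fixes the parameters and collects multilinear estimates. In Section~\ref{s:nls} we carry out the tuning and prove (3) for the NLS equation. In Section~\ref{s:packets} we reduce the dynamics of one packet, and of the difference of two packets, to that equation. Section~\ref{s:energy} gives bounds for a chain of packets which are uniform in its length. In Section~\ref{s:far} we prove (1) and (2), and in Section~\ref{s:proof} we prove Theorem~\ref{t:main}.

\section{Notation and multilinear estimates}\label{s:notation}

\subsection{Parameters and norms}

We choose integers $K\ll q\ll\delta^{-1}\ll k$, each large in terms of the previous ones and of $s,\beta,m$. We set
\[
\lambda_n=2^{q^n},\quad R_n=\lambda_n^K,\quad L_n=\lambda_n^\delta,\quad \eps_n=(L_n/\lambda_n)^{\frac12},\quad W_n=L_n^{100},\quad\sigma_n=W_{n+1}^{-100}.
\]
Packet $n$ will have frequency $\lambda_n$, position $R_n$, growth rate $L_n$, slope $\eps_n$, and width $W_n$ in NLS units. We only consider $n\geq n_0$, where $n_0$ is chosen last.

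In exponents, $C$ denotes an absolute constant. Implicit constants may depend on $K,q,\delta,k$ and on the background $\varphi_*$ of Section~\ref{s:energy}, but not on $n$, $n_0$ or the number of packets. Thus
\begin{equation}\label{hier}
L_n^C\leq\sigma_n^{-\frac1{100}},\qquad \sigma_n^{-1}\leq\eps_n^{-\frac1{100}},\qquad\lambda_n^C\leq R_n^{\frac1{100}},\qquad R_n^C\leq\lambda_{n+1}^{\frac1{100}}.
\end{equation}
When $n$ is fixed we drop the index. We then write $X\lessapprox Y$, or $X=\tO(Y)$, for $|X|\lesssim L^CY$.

The norm and inner product of $L^2(\R)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. We write $f=\int\hat fe^{ix\xi}d\xi$ and
\[
\la\xi\ra=(4+\xi^2)^{\frac12},\quad\ell(\xi)=\log\la\xi\ra,\quad\|f\|_{\cA}=\|\la\xi\ra^6\hat f\|_{L^1},\quad\|f\|_\pm=\|\ell(D)^{\pm\frac12}f\|.
\]
We fix an even function $\vartheta\in C_c^\infty(-\frac14,\frac14)$ with $0\leq\vartheta\leq1$ and $\vartheta=1$ on $[-\frac18,\frac18]$.

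\subsection{The equation}

Let $\omega(\xi)=2\xi\log|\xi|$ and $G(z)=z-\arcsinh z=\sum c_pz^p$, where $p=3,5,\dots$ and $c_3=\frac16$. Then \eqref{SQG} reads
\[
\varphi_t=\cF(\varphi):=i\omega(D)\varphi+\D_xN(\varphi),\qquad N(\varphi)=\int G\Big(\frac{\Delta_y\varphi}{|y|}\Big)dy=\sum_p c_pN_p(\varphi,\dots,\varphi).
\]
The derivative of $N$ is the symmetric operator
\[
S(\varphi)v=\int G'\Big(\frac{\Delta_y\varphi}{|y|}\Big)\frac{\Delta_yv}{|y|}\,dy.
\]
We use the following consequence of the local well-posedness theorem and the energy estimates of \cite{AA1}.

\begin{theorem}[\cite{AA1}]\label{t:lwp}
Data in $H^\infty(\R)$ give rise to a unique $H^\infty$ solution of \eqref{SQG}, which persists as long as its $H^3$ norm is bounded. On compact time intervals it depends continuously on the data in each $H^j$, $j\geq3$.
\end{theorem}

The mass, Hamiltonian and first moment are
\[
M=\|\psi\|^2,\qquad H=(\log|D|\psi,\psi)+\sum_pH_{p+1},\qquad X=\int(x-x_0)\psi^2dx,
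\]
where $H_{p+1}=\frac{c_p}{p+1}(N_p(\psi),\psi)$. Suppose that $\psi$ is smooth and compactly supported, has small slope, and solves $\psi_t=\cF(\psi)+f$. Then
\begin{equation}\label{cons}
\begin{gathered}
M'=2(\psi,f),\qquad H'=(2\log|D|\psi+N(\psi),f),\\
X'=-2(H+M)-4\sum_p(p-1)H_{p+1}+2((x-x_0)\psi,f).
\end{gathered}
\end{equation}
To see the last identity, note that $\cF=\D_x\nabla H$, so that $(x\psi,\cF(\psi))=-\frac d{dJ}H(J\psi(J\cdot))|_{J=1}$. Under this dilation $H_{p+1}$ is multiplied by $J^{2p-1}$, and the quadratic part becomes $J(\log|D|\psi,\psi)+MJ\log J$.

\subsection{Symbols}

The symbol of $N_p$ is
\[
T_p=\int\prod_{j=1}^p(e^{i\xi_jy}-1)\frac{dy}{|y|^p}=-\frac12\int\prod_{j=0}^p(e^{i\xi_jy}-1)\frac{dy}{|y|^p},\qquad \xi_0=-\sum_{j=1}^p\xi_j.
\]
It is real, even, and symmetric in $\xi_0,\dots,\xi_p$. We note that
\begin{equation}\label{T3}
T_3(1,1,-1)=-4\int_0^\infty(1-\cos y)^2y^{-3}dy=-4\log2.
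\end{equation}

\begin{lemma}\label{l:symbol}
Writing $\eta=\xi_p$, we have $|\D_{\xi_1}T_3|\lesssim\ell(\eta)\la\xi_2\ra$ and
\[
|T_p|\lesssim\ell(\eta)\la\xi_1\ra\prod_{1<j<p}|\xi_j|,\qquad
|\D_\eta T_p|\lesssim\frac p{\la\eta\ra}\max_{1\leq j<p}\la\xi_j\ra\,\la\xi_1\ra\la\xi_2\ra\prod_{2<j<p}|\xi_j|.
\]
\end{lemma}

\begin{proof}
The function $e_j(y)=(e^{i\xi_jy}-1)/y$ satisfies $|e_j|\leq\min(|\xi_j|,2/|y|)$ and $|e_j'|\lesssim|\xi_j|\min(|\xi_j|,1/|y|)$. The first two bounds follow by splitting the integral at $|y|=1$. Next, $\D_\eta T_p$ is the Fourier integral of $i\sgn(y)\prod_{j<p}e_j$. The same splitting bounds the $L^1$ norm and the total variation of this function, which gives the last estimate.
\end{proof}

Multilinear expressions will be estimated by combining this lemma with Young's inequality in frequency. For a symbol $a(x,\eta)$ with Fourier transform $\hat a(\zeta,\eta)$ in $x$, we set
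\[
\|a\|_0=\int\la\zeta\ra^3\sup_\eta\big(|\hat a|+\la\eta\ra|\D_\eta\hat a|\big)d\zeta,\qquad\|a\|_{\log}=\|\ell(\eta)^{-1}a\|_0.
\]
We identify $a$ with the operator $a(x,D)$.

\begin{lemma}\label{l:ops}
a) We have $\|bu\|_\pm\lesssim\|b\|_0\|u\|_\pm$ and
\[
\|au\|_-+\|a_xu\|_-\lesssim\|a\|_{\log}\|u\|_+,\qquad\|[a\D_x,b]u\|_-\lesssim\|a\|_{\log}\|b\|_0\|u\|_+.
\]
If $b=b(x)$, then $\|b\|_0$ may be replaced by $\|b'\|_0$ in the last bound.

b) Let $\|\widehat{\phi_x}\|_{L^1}\leq\frac12$, $k-1\leq\kappa\leq k$, and $\mathcal C(\phi)=[\la D\ra^\kappa,S(\phi)]\phi_x$. Then
\[
\|S(\phi)\|_{\log}\lesssim\|\phi\|_\cA^2,\qquad\|\mathcal C(\phi)\|_-\lesssim\|\phi\|_\cA^2\|\la D\ra^\kappa\phi\|_+.
\]
\end{lemma}

\begin{proof}
For a) we use Young's inequality, together with $\la\eta+\zeta\ra\leq\la\eta\ra\la\zeta\ra$ and $\ell(\eta+\zeta)\lesssim\ell(\eta)\ell(\zeta)$. With $a_1=i\eta a$, the commutator has the kernel
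\[
\big(\hat a_1(\zeta,\eta+\zeta')-\hat a_1(\zeta,\eta)\big)\hat b(\zeta',\eta)-\hat a_1(\zeta,\eta)\big(\hat b(\zeta',\eta+\zeta)-\hat b(\zeta',\eta)\big),
\]
to which we apply the mean value theorem.

The first bound in b) follows from Lemma~\ref{l:symbol}. The part of $\mathcal C$ of degree $p$ has the symbol $ipc_p(\la\xi_0\ra^\kappa-\la\xi_p\ra^\kappa)\xi_pT_p$. Let $\eta,\eta'$ be the largest and second largest input frequencies. The symbol is then bounded by a constant multiple of $p^{k+2}\ell(\xi_0)^{\frac12}\ell(\eta)^{\frac12}\la\eta\ra^\kappa\la\eta'\ra^3$ times the product of the remaining $|\xi_j|$. We conclude by Young's inequality and summation in $p$.
\end{proof}

\begin{lemma}[Division]\label{l:div}
Let $h$ be smooth and odd, with $h''$ compactly supported. If $\xi_0+\dots+\xi_3=0$, then $|\sum h(\xi_j)|\lesssim|\sum\omega(\xi_j)|$.
\end{lemma}

\begin{proof}
Let $f$ be odd. Up to a sign which depends only on the $\xi_j$, the sum $\sum f(\xi_j)$ has one of the forms
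\[
f(a+b+c)-f(a)-f(b)-f(c),\qquad f(a)+f(a+b+c)-f(a+b)-f(a+c),
\]
with $a,b,c\geq0$. Both are nonnegative if $f$ is convex on $[0,\infty)$. Since $\omega''=2/\xi$, this applies to $f=c'\omega\pm h$ with $c'$ large.
\end{proof}

\subsection{The linear flow}

For $|t|\leq1$ and any $j$ we have
\begin{equation}\label{kernel}
e^{it\omega(D)}f=\Gamma_t*f+\Gamma_t^{hi}*f'',\qquad|\D^j\Gamma_t|\lesssim_j\ell(x)\la x\ra^{-2-j},\qquad|\Gamma_t^{hi}|\lesssim_j\la x\ra^{-j}.
\end{equation}
Indeed, the $j$-th derivative of $\vartheta(e^{it\omega}-1)$ is $O(|\xi|^{1-j}|\log|\xi||)$, and a dyadic decomposition gives the bound on $\Gamma_t$. The bound on $\Gamma^{hi}_t$ holds since all derivatives of $(1-\vartheta)\xi^{-2}e^{it\omega}$ are integrable.

Let $\chi$ be a bump function at scale $r\gtrsim1$, and $I$ a neighborhood of its support of width comparable to $r$. Then
\begin{equation}\label{comm}
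\|[\chi,\omega(D)]v\|_-\lesssim\frac{\ell(r)}r\|v\|_+,\qquad\|[\chi,\omega(D)]v\|\lesssim\frac{\ell(r)}r\big(\|v\|+\|v\|_{H^1(I)}\big).
\end{equation}
This follows from $|\omega(\eta+\zeta)-\omega(\eta)|\lesssim|\zeta|(\ell(\eta)+|\log|\zeta||)$. For the part of $v$ away from $\supp\chi$ we use instead that, off the diagonal, the kernel of $2\log|D|$ is $-|x-x'|^{-1}$.

\section{The envelope equation}\label{s:nls}

In this section $n$ is fixed, and we study the NLS equation on an interval $[0,\tau_1]$ with $\tau_1\leq L$. We write
\[
\cN(A)=A_\tau-i(A_{yy}+|A|^2A),\qquad\cL_Aw=w_\tau-i(w_{yy}+2|A|^2w+A^2\bar w),
\]
and $\|w\|_{(\nu)}=\sup_\tau e^{-\nu\tau}\|w(\tau)\|$. Direct computation gives
\begin{equation}\label{basic}
\frac d{d\tau}\|w\|\leq\|A\|_{L^\infty}^2\|w\|+\|\cL_Aw\|,\qquad\frac d{d\tau}\im(w,z)=\im(\cL_Aw,z)+\im(w,\cL_Az).
\end{equation}
We work near the wide wave train
\[
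A_0=\rho e^{i\tau\rho^2},\qquad\rho(y)=\vartheta(y/8W),
\]
which equals $e^{i\tau}$ for $|y|\leq W$.

\subsection{The linearized equation}

Solutions of $\cL_{A_0}w=0$ can grow like $e^\tau$. However, they are controlled with only a polynomial loss by their values at both endpoints. Let $\cJ=\vartheta(y/16W)\la D\ra^{-1}$, which is compact on $L^2$.

\begin{lemma}\label{l:twopoint}
Let $\Theta_\nu=e^{-\nu\tau_1}\|w(\tau_1)\|+\int_0^{\tau_1}e^{-\nu\tau}\|\cL_{A_0}w\|d\tau$. Then
\[
\|w\|_{(0)}\lesssim L^2(\|\cJ w(0)\|+\Theta_0).
\]
If $w(0)=0$, then also $\|w\|_{(1/2)}\lesssim L^2\Theta_{1/2}$.
\end{lemma}

\begin{proof}
i) Let $\nu\in\{0,\frac12\}$, and consider $z_\tau=i(z_{yy}+\rho_0^2(z+\bar z))+f$ with constant $\rho_0\in[0,1]$. For $z=a+ib$ the homogeneous system is
\begin{equation}\label{ab}
\hat a_\tau=\xi^2\hat b,\qquad\hat b_\tau=(2\rho_0^2-\xi^2)\hat a.
\end{equation}
For $|\xi|\geq2$ its propagator is uniformly bounded. For $|\xi|\leq2$ we put it in triangular form by a unitary matrix. We integrate each of the two scalar equations from $0$ if its eigenvalue has real part at most $\nu$, and from $\tau_1$ otherwise. By Plancherel and Minkowski,
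\[
\|z\|_{(\nu)}\lesssim L\Big(\|z(0)\|+e^{-\nu\tau_1}\|z(\tau_1)\|+\int e^{-\nu\tau}\|f\|d\tau\Big).
\]

ii) Let $u=\la D\ra^{-1}w$. Commuting $\la D\ra^{-1}$ with the slowly varying potentials, we find
\[
\|\cL_{A_0}u\|_{H^1}\lesssim\|\cL_{A_0}w\|+L^2W^{-1}\|w\|.
\]
Take a partition $\sum\chi_j^2=1$ at scale $W^{\frac12}$. We apply i) to $\chi_je^{-i\tau\rho^2}u$, with $\rho$ frozen on $\supp\chi_j$. The errors from the phase, the cutoffs and the freezing have square sum $O(W^{-\frac12}\|u\|_{H^1})$. Hence
\begin{equation}\label{ulow}
\|u\|_{(\nu)}\lesssim L(\|u(0)\|+\Theta_\nu)+L^2W^{-\frac12}\|w\|_{(\nu)}.
\end{equation}

iii) The energy $\int|u_y|^2-2\rho^2|u|^2-\re(\bar A_0^2u^2)\,dy$ has derivative $O(\|u\|^2+\|u\|_{H^1}\|\cL_{A_0}u\|_{H^1})$. We integrate from $\tau_1$ if $\nu=0$, and from $0$ if $\nu=\frac12$ and $w(0)=0$. In both cases,
\[
\|w\|_{(\nu)}\lesssim L^{\frac12}\|u\|_{(\nu)}+\Theta_\nu.
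\]
Together with \eqref{ulow} and $W=L^{100}$, this proves the second claim.

For the first claim, note that $(1-\vartheta(y/16W))u$ solves the free Schr\"odinger equation with a source of size $O(\|\cL_{A_0}u\|+W^{-1}\|w\|)$. Integrating from $\tau_1$ gives
\[
\|u(0)\|\lesssim\|\cJ w(0)\|+\Theta_0+L^3W^{-1}\|w\|_{(0)},
\]
which we insert in \eqref{ulow}.
\end{proof}

\begin{corollary}\label{c:inverse}
There is a real-linear map $\mathcal Z:L^2_{\tau,y}\to L^2_y$ of norm $O(L^3)$ such that the solution of $\cL_{A_0}z=f$, $z(0)=\cJ^*\mathcal Zf$, satisfies $\|z\|_{(0)}\lesssim L^4\|f\|_{L^2_{\tau,y}}$.
\end{corollary}

\begin{proof}
For $h\in L^2_{\tau,y}$, let $\cL_{A_0}w_h=h$ with $w_h(\tau_1)=0$. By Lemma~\ref{l:twopoint}, the functional $(\cJ w_h(0),h)\mapsto\int\im(w_h,f)d\tau$ has norm $O(L^3\|f\|_{L^2_{\tau,y}})$. The Riesz theorem gives $z_0,z_1$ of this size, linear in $f$, with
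\[
\int\im(w_h,f)d\tau=-\im(\cJ w_h(0),z_0)-\int\im(h,z_1)d\tau.
\]
Set $\mathcal Zf=z_0$. The identity in \eqref{basic} shows that $z=z_1$. The inequality in \eqref{basic} then bounds $\|z\|_{(0)}$.
\end{proof}

\subsection{The reference envelope}

We first improve $A_0$ to
\[
A_1=e^{i\tau\rho^2}\Big(\rho+\sum_{j=1}^{200q}W^{-2j}a_j(\tau,y/W)\Big).
\]
Expanding $\cN(A_1)$ in powers of $W^{-2}$ gives equations $\D_\tau a_j-i\rho^2(a_j+\bar a_j)=f_j$, where $f_j$ is determined by the earlier terms. We solve them with $a_j(0)=0$ by integrating first the real part and then the imaginary part. By induction, $a_j$ is a polynomial in $\tau$ of degree at most $6j-2$, with smooth coefficients supported in $1\leq|y/W|\leq2$. Thus $A_1=e^{i\tau}$ for $|y|\leq W$, and $\|\cN(A_1)\|\leq\sigma^2$.

Next we add a decaying sideband, which is what makes the packet sensitive to a gain. Let $Z=e^{i\tau}(a+ib)$, where
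\[
\hat a=W^{\frac14}\vartheta\big(W^{\frac12}(|\xi|-1)\big)e^{-\gamma\tau},\qquad\hat b=-\gamma\xi^{-2}\hat a,\qquad\gamma=|\xi|\sqrt{2-\xi^2}.
\]
By \eqref{ab}, $\cL_{e^{i\tau}}Z=0$. Since $\gamma=1+O(W^{-1})$ on the support of $\hat a$, the function $e^\tau Z$ is rapidly decreasing at scale $W^{\frac12}$, and
\begin{equation}\label{Z}
\|a\|\approx\|Z\|_{H^1}\approx e^{-\tau},\qquad\|Z\|_{H^1(|y|\geq W)}\lesssim\sigma^3e^{-\tau}.
\end{equation}
The reference envelope $A_*=A_1+\sigma Z$ therefore satisfies
\begin{equation}\label{Astar}
\|\cN(A_*)\|\lesssim\sigma^2,\qquad\|A_*-A_0\|_{H^1}\lesssim L^4W^{-\frac32}.
\end{equation}

All the envelopes that we encounter will satisfy
\begin{equation}\label{env}
\|A\|_{H^1}\leq W^2,\qquad\|\cN(A)\|\leq\sigma^2\qquad\text{on }[0,\tau_1].
\end{equation}
The next lemma turns the requirement that $A$ stay near $A_*$ into a fixed point condition on the data.

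\begin{lemma}\label{l:tune}
Let $A$ satisfy \eqref{env}, and let $A(0)=A_*(0)+\cJ^*z_0+z'$ with $\|z'\|\leq\sigma^2$. Put $z=A-A_*-e^{i\tau\D_y^2}z'$. Let $f(\tau)$ be the radial retraction of $\cL_{A_0}z(\tau)$ to the ball of radius $\sigma^{\frac74}$ in $L^2$, and set $\mathcal G(A,z_0)=\mathcal Zf$. Then $\|\mathcal G(A,z_0)\|\leq\sigma$. If $\mathcal G(A,z_0)=z_0$, then
\begin{equation}\label{tuned}
\|A-A_*\|_{(0)}\lesssim\sigma^{\frac32}.
\end{equation}
\end{lemma}

\begin{proof}
Corollary~\ref{c:inverse} gives $\|\mathcal Zf\|\lesssim L^{\frac72}\sigma^{\frac74}$. Assume that $\mathcal Zf=z_0$. As long as $\|z\|\leq L^5\sigma^{\frac74}$, interpolation with \eqref{env} gives $\|A-A_*\|_{L^\infty}\leq W^{-1}$. Subtracting the equations for $A$ and $A_*$, we get
\[
\|\cL_{A_0}z\|\lesssim\sigma^2+W^{-1}\|z\|\ll\sigma^{\frac74}.
\]
Thus $\cL_{A_0}z=f$ up to that time, and Corollary~\ref{c:inverse} yields $\|z\|\lesssim L^{\frac92}\sigma^{\frac74}$. We conclude by continuity.
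\end{proof}

\subsection{The effect of a small gain}

The gradient of the reference envelope has size about $W^{-\frac12}$. We now show that a very small gain of one sign forces it to become much larger.

\begin{proposition}\label{p:fire}
Let $\tau_1=L^{\frac12}$. Let $A,A^\sharp$ satisfy \eqref{env} and $A^\sharp(0)=A(0)$. Assume that $A$ satisfies \eqref{tuned} and $\|A_y\|\leq1$. Let $e^{-\tau_1/4}\leq g_*\leq\sigma^{10}$, and let $g(\tau)$ be real with
\begin{equation}\label{g}
|g|\leq g_*,\qquad g\geq-L^{-1}\sigma^{\frac1{10}}g_*,\qquad g(\tau)\geq\sigma^{\frac1{10}}g_*\quad\text{for }\tau\geq1.
\end{equation}
Suppose that
\begin{equation}\label{gain}
\|\cN(A^\sharp)-\cN(A)-gA^\sharp\|_{(1/2)}\leq\sigma^2\big(\|A^\sharp-A\|_{(1/2)}+g_*\big).
\end{equation}
Then $\int_0^{\tau_1}\|A^\sharp_y\|^2d\tau\geq W^{-\frac12}$.
\end{proposition}

\begin{proof}
Suppose that the conclusion fails.

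i) We first show that $u=A^\sharp-A_0$ stays small. Let $\alpha=\re(e^{-i\tau\rho^2}u)$ and $p=\|u\|_{L^\infty}+\|u\|_{L^\infty}^2$. We have
\[
\D_\tau(e^{-i\tau\rho^2}u)=ie^{-i\tau\rho^2}A^\sharp_{yy}+2i\rho^2\alpha+O(p|u|)+O_{L^2}(\sigma^2).
\]
We take the real part, and separately pair with $e^{-i\tau\rho^2}u$. This gives
\[
\frac d{d\tau}\|\alpha\|_{H^{-1}}\lesssim\|A^\sharp_y\|+p\|u\|+\sigma^2,\qquad\frac d{d\tau}\|u\|\lesssim\|\alpha\|+p\|u\|+W^{-1}.
\]
Also $\|\alpha\|\lesssim\|\alpha\|_{H^{-1}}+\|u_y\|+LW^{-1}\|u\|$, and by assumption $\int\|u_y\|^2d\tau\lesssim W^{-\frac12}$. As long as $\|u\|\leq W^{-\frac18}$, the inequality $\|u\|_{L^\infty}^2\leq\|u\|\|u_y\|$ gives $\int p\,d\tau\leq W^{-\frac18}$. The differential inequalities then give $\|u\|\lesssim L^2W^{-\frac14}$. By continuity, these bounds hold on $[0,\tau_1]$.

ii) Let $v=A^\sharp-A$. Since $\|A-A_0\|_{L^\infty}\lesssim W^{-1}$,
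\[
\cL_{A_0}v=\cN(A^\sharp)-\cN(A)+O\big((p+W^{-1})|v|\big).
\]
Lemma~\ref{l:twopoint} and \eqref{gain} give $\|v\|_{(1/2)}\lesssim L^2(e^{-\tau_1/2}+W^{\frac12}g_*+W^{-\frac18}\|v\|_{(1/2)})$. Therefore
\begin{equation}\label{slow}
\|v(\tau)\|\leq Wg_*e^{\tau/2}.
\end{equation}

iii) We remove the change in the amplitude and phase of the wave train. Let $g_1=\int_0^\tau g$, $g_2=\int_0^\tau g_1$, and
\[
w=v-(g_1+2i\rho^2g_2)A.
\]
Then $w(0)=0$ and $\|w\|\lesssim Wg_*e^{\tau/2}$. The terms of $\cN(A^\sharp)-\cN(A)$ which are nonlinear in $v$ are $O(W^3\|v\|^{\frac32})$ in $L^2$. Hence \eqref{env}, \eqref{gain} and \eqref{slow} yield
\begin{equation}\label{weq}
\cL_Aw=2ig_1(|A|^2-\rho^2)A-2g_2\big(2(\rho^2)_yA_y+(\rho^2)_{yy}A\big)+O_{L^2}(\sigma^{\frac32}g_*e^{3\tau/4}).
\end{equation}
The first two terms on the right are $O(W^{-1}(|g_1|+|g_2|))$ in $L^2$. Set $\mathfrak g=\int_0^{\tau_1}|g_1|e^{-2\tau}d\tau$. Since $\|A\|_{L^\infty}^2\leq\frac32$, the inequality in \eqref{basic} implies
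\begin{equation}\label{wint}
\int_0^{\tau_1}e^{-2\tau}\|w\|d\tau\lesssim W^{-1}\mathfrak g+\sigma^{\frac32}g_*.
\end{equation}

iv) Finally we pair $w$ with $Z$. For $|y|\leq W$ we have $\rho=1$ and $A=e^{i\tau}+\sigma Z+O_{L^2}(\sigma^{\frac32})$. Elsewhere $Z$ is negligible by \eqref{Z}. Thus
\[
\|\cL_AZ\|\lesssim\sigma e^{-2\tau}+\sigma^{\frac32}e^{-\tau},\qquad\im(\cL_Aw,Z)=4\sigma g_1\|a\|^2+O(\sigma^{\frac32}g_*e^{-\tau/4}).
\]
We integrate the identity in \eqref{basic}. The boundary term is $O(Wg_*e^{-\tau_1/2})$, so by \eqref{wint},
\[
\int_0^{\tau_1}g_1\|a\|^2d\tau\lesssim W^{-1}\mathfrak g+W\sigma^{\frac12}g_*.
\]
On the other hand, $g_1\geq\sigma^{\frac1{10}}g_*((\tau-1)_+-L^{-1})$ by \eqref{g}, and $\|a\|^2\approx e^{-2\tau}$. So the left side is $\gtrsim\mathfrak g\gtrsim\sigma^{\frac1{10}}g_*$, a contradiction.
\end{proof}

\section{Reduction to the envelope equation}\label{s:packets}

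In this section $n$ is again fixed. We use the units \eqref{scaling} in which the carrier frequency is $1$, so that a unit of the original time has length $\lambda=L\eps^{-2}$. Let $\Pi_\mu$ be the sharp projection to $||\xi|-1|\leq\mu$, and $\Pi_\mu^\perp=1-\Pi_\mu$. Let $P_{>L}$ be the sharp projection to $|\xi|>L$. We set
\[
c_0=(2\log2)^{-\frac12},\qquad\mu_0=\eps^{\frac34},\qquad\mathcal MB=2c_0\eps\re\big(e^{-ix}B(\eps x)\big).
\]

\begin{definition}\label{d:packet}
A real function $\psi\in C^1_tL^2\cap C_tH^8$ on $[0,t_1]$, $t_1\leq\lambda$, is a \emph{packet} if
\[
\|\psi_t-\cF(\psi)\|+\|P_{>L}\psi\|_{H^8}+\|\psi(0)-\mathcal MB\|\leq\eps^{10}
\]
for some $B$ with $\supp\hat B\subset[-\eps^{-\frac18},\eps^{-\frac18}]$, $\|B\|^2\lesssim W$ and $\|B_y\|^2\lesssim W^{-1}$. Its \emph{envelope} $A$ is defined by
\[
1_{|D+1|\leq\mu_0}\psi=c_0\eps e^{-ix}A(\eps^2t,\eps(x+2t)).
\]
\end{definition}

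Fix a smooth even symbol $e$ which equals $\log|\xi|-1+|\xi|^{-1}$ near $\pm1$, is positive elsewhere, and equals $1$ for $|\xi|\geq2$. The \emph{kinetic energy} of a packet is
\[
\cK=c_0^{-2}\eps^{-3}(e(D)\psi,\psi).
\]
Since $e\sim\frac12(|\xi|-1)^2$ near $\pm1$, we have $\cK\geq\frac12\|A_y\|^2$ and $\cK(0)\lesssim W^{-1}$.

\subsection{A single packet}

The following bounds hold whether or not the instability develops.

\begin{proposition}\label{p:packet}
The envelope of a packet satisfies \eqref{env}. Moreover, for $\eps\leq\mu\leq\frac14$,
\begin{gather}
\cK\lesssim W^3,\qquad\|\psi\|_{H^8}^2\lesssim\eps W,\qquad\|\psi\|_\cA\lesssim\eps W,\qquad\|\Pi_{1/4}^\perp\psi\|_{H^8}\lessapprox\eps^2,\label{pk1}\\
\|\Pi_\mu^\perp\psi\|_{H^8}\lessapprox\eps^{\frac32}\mu^{-1},\qquad\|\Pi_\mu^\perp\psi\|_\cA\lessapprox\eps^{\frac32}\mu^{-\frac12},\label{pk2}\\
H_4=-\tfrac12c_0^2\eps^3\big(\|A\|_{L^4}^4+O(\eps^{\frac18})\big),\qquad\big[\cK-\tfrac12\|A\|_{L^4}^4\big]_0^t=O(\eps^{\frac18}).\label{pk3}
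\end{gather}
\end{proposition}

\begin{proof}
Since $(\cF(\psi),\psi)=0$, we have $\|\psi\|^2\lesssim\eps W$. We make the bootstrap assumption $\cK\leq W^4$. Cauchy-Schwarz and the bound on $P_{>L}\psi$ then give \eqref{pk2}, as well as $\|\psi\|_\cA\lesssim\eps(W\cK)^{\frac14}+\eps$.

Let $I_p[\varsigma]$ denote the $p$-linear form in $\psi$ with symbol $\varsigma$ on $\sum\xi_j=0$, normalized by $I_p[1]=\int\psi^p$. Put $h=\xi e$. The quartic part of $\frac d{dt}(e(D)\psi,\psi)$ is $-\frac i{12}I_4[T_3\sum h(\xi_j)]$. It is cancelled by adding the correction $I_4[\varsigma]$, where
\[
\varsigma=\frac{T_3}{12}\,\frac{\sum h(\xi_j)}{\sum\omega(\xi_j)},\qquad|\varsigma|\lesssim|T_3|
\]
by Lemma~\ref{l:div}. Thus
\[
\frac d{dt}\big((e(D)\psi,\psi)+I_4[\varsigma]\big)=I_6[\varsigma_6]+\tO(\eps^7).
\]
Here $\varsigma_6$ is the symmetrization of a linear combination of $T_5\sum h(\xi_j)$ and
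\[
\varsigma(\xi_1,\xi_2,\xi_3,\xi_4+\xi_5+\xi_6)\,(\xi_4+\xi_5+\xi_6)\,T_3(\xi_4,\xi_5,\xi_6).
\]

Near $\pm1$ we have $h=\frac12\omega-\xi+\sgn\xi$, so $\varsigma=T_3/24$ near $(1,1,-1,-1)$. Near $\pm(1,1,1,-3)$ the denominator of $\varsigma$ does not vanish. Hence $\varsigma_6$ is Lipschitz near $(1,1,1,-1,-1,-1)$. It vanishes at that point, being odd and symmetric. Therefore
\[
|\varsigma_6|\lesssim\sum_je(\xi_j)^{\frac12}\prod_j\la\xi_j\ra^3,\qquad|I_6[\varsigma_6]|\lessapprox\eps^{\frac32}\eps^{\frac12}\eps^4.
\]
Integrating in time, we obtain
\begin{equation}\label{almost}
\big[(e(D)\psi,\psi)+I_4[\varsigma]\big]_0^t=\tO(\eps^4).
\end{equation}

In both $I_4[\varsigma]$ and $H_4=I_4[T_3/24]$ we replace $\psi$ by $\Pi_{\mu_0}\psi$ and freeze the symbol. By \eqref{pk2} this costs $\tO(\eps^{3+\frac14})$. By \eqref{T3} the result is $-\frac12c_0^2\eps^3\|A\|_{L^4}^4$, which proves \eqref{pk3}. Since $\|A\|_{L^4}^4\lesssim W^{\frac32}\cK^{\frac12}$, we get $\cK\lesssim W^3$. This closes the bootstrap and gives the first three bounds in \eqref{pk1}.

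The proof of \eqref{almost} also applies when $e$ is replaced by a smooth even cutoff which vanishes within $\frac18$ of $\pm1$ and equals $1$ beyond distance $\frac14$. In that case $\varsigma$ vanishes if all four frequencies are within $\frac18$ of $\pm1$, so $I_4[\varsigma]=\tO(\eps^4)$ by \eqref{pk2}. This gives the last bound in \eqref{pk1}.

Finally we project the equation to $|\xi+1|\leq\mu_0$. For the linear part we use
\begin{equation}\label{taylor}
\omega(-1+\zeta)=2\zeta-\zeta^2+O(|\zeta|^3).
\end{equation}
In the nonlinearity we keep only $N_3$, replace $\psi$ by $\Pi_{\mu_0}\psi$, freeze the symbol, and remove the projection from $|A|^2A\in H^1$. Each step has relative error $\tO(\eps^{\frac14})$. By \eqref{T3} and the choice of $c_0$, we obtain $\|\cN(A)\|\lessapprox\eps^{\frac14}$. Then \eqref{env} follows from \eqref{hier}.
\end{proof}

\subsection{Differences of packets}

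We will compare packets whose distance is far smaller than the above error in the NLS approximation. For this we need a Lipschitz bound for the error.

\begin{proposition}\label{p:diff}
Let $\psi,\psi^\sharp$ be packets with the same initial value, let $v=\psi^\sharp-\psi$, and let $g(\tau)$ be real with $|g|\leq g_*$. Put
\[
\cV=\sup_te^{-\eps^2t/2}\|v(t)\|+\eps^{\frac12}g_*,\qquad\cV_t=e^{\eps^2t/2}\cV,
\]
and assume that
\begin{equation}\label{diffhyp}
\|v_t-\cF(\psi^\sharp)+\cF(\psi)-\eps^2g(\eps^2t)\psi^\sharp\|+\|P_{>L}v\|_{H^2}\leq\eps^{10}\cV_t.
\end{equation}
Then the envelopes satisfy \eqref{gain}.
\end{proposition}

\begin{proof}
We have $\|v\|_{H^2}\lessapprox\cV_t$ and $N(\psi^\sharp)-N(\psi)=\int_0^1S(\psi+\theta v)v\,d\theta$. Let $\phi_\theta=\Pi_{\eps^{7/8}}(\psi+\theta v)$. By \eqref{pk2},
\begin{equation}\label{veq}
v_t-i\omega(D)v=\frac12\int_0^1\D_xN_3(\phi_\theta,\phi_\theta,v)d\theta+\eps^2g\psi^\sharp+\tO_{L^2}(\eps^{2+\frac1{16}}\cV_t).
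\end{equation}
We also have
\begin{equation}\label{profiles}
\|(\D_t-i\omega(D))v\|\lessapprox\eps^2\cV_t,\qquad\|(\D_t-i\omega(D))\phi_\theta\|_\cA\lessapprox\eps^3.
\end{equation}

We first show that $v$ is concentrated near the frequencies $\pm1$. Let $0\leq b\leq1$ be even, with $|b'|\lesssim\mu_0^{-1}$. We take $b=0$ within $\mu_0/4$ of $\pm1$ and for $|\xi|\geq2L$, and $b=1$ at those $|\xi|\leq L$ which are further than $\mu_0/2$ from $\pm1$. By \eqref{veq} and \eqref{pk2}, the derivative $\frac d{dt}(b(D)v,v)$ equals, up to $\tO(\eps^{2+\frac1{16}}\cV_t^2)$, the $\theta$-average of the form in $(v,\phi_\theta,\phi_\theta,v)$ with symbol
\[
-\tfrac i2\big(\xi_0b(\xi_0)+\xi_3b(\xi_3)\big)T_3.
\]

If $\xi_1,\xi_2$ have opposite signs, then $|\xi_0+\xi_3|\leq2\eps^{\frac78}$, and the symbol is $\tO(\eps^{\frac18})$.

Otherwise, by symmetry, $\xi_1,\xi_2$ are near $-1$, and $\xi_0=1+\zeta$ with $|\zeta|\geq\mu_0/5$. We claim that $|\sum\omega(\xi_j)|\gtrsim\mu_0^2$. For $|\zeta|\leq\frac12$ the sum is comparable to $|\xi_0+\xi_1||\xi_0+\xi_2|$, since $\omega''\approx1$ on $[\frac13,2]$. For $|\zeta|\geq\frac12$ it equals $\omega(1+\zeta)+\omega(1-\zeta)+o(1)$. This even function of $\zeta$ vanishes at $0$ and has derivative $2\log|\frac{1+\zeta}{1-\zeta}|>0$ for $\zeta>0$, which proves the claim. We may therefore integrate by parts in time. By \eqref{profiles}, the total contribution of this case is $\tO(\eps^2\mu_0^{-2}\cV_t^2)$.

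We conclude that
\[
\|\Pi_{\mu_0/2}^\perp v\|_{H^2}\lessapprox\eps^{\frac1{32}}\cV_t,\qquad\text{and hence}\qquad\cV\lesssim\eps^{\frac12}\big(\|A^\sharp-A\|_{(1/2)}+g_*\big).
\]
Now replace $v$ by $\Pi_{\mu_0/2}v$ in the cubic term of \eqref{veq}. The projection to $|\xi+1|\leq\mu_0$ then selects exactly the products with two frequencies near $-1$ and one near $1$. We freeze the symbol, use \eqref{taylor}, and restore $\Pi_{\mu_0}$ in all three factors. The $\theta$-integral becomes $i(|A^\sharp|^2A^\sharp-|A|^2A)$. This gives \eqref{gain} with $\tO(\eps^{\frac1{32}})$ in place of $\sigma^2$, which suffices by \eqref{hier}.
\end{proof}

\section{Energy estimates for a chain of packets}\label{s:energy}

In this section we construct smooth solutions with arbitrarily many packets on a fixed time interval.

Let $\sum_{j\geq0}\chi_j=1$ be a dyadic partition in $x$, with $\chi_j$ supported in $\frac58\leq2^{-j}|x|\leq\frac74$. Let $\tilde\chi_j$ be dyadic enlargements, equal to $1$ near $\supp\chi_j$ and supported in $\frac9{16}\leq2^{-j}|x|\leq\frac{15}8$. For $j=0$ the lower bounds are omitted.

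We fix a real background $\varphi_*$ with $\hat\varphi_*\in C_c^\infty(\R\setminus0)$. We take $\|\varphi_*\|_{H^s}$ so small that the Fourier transform of each $\D_x(\tilde\chi_j\varphi_*)$ has $L^1$ norm at most $\frac14$. Such $\varphi_*$ are dense in a ball of $H^s$. Given $\bar n\geq n_0$ and $z_n\in L^2$ with $\|z_n\|\leq\sigma_n$, we consider the data
\begin{equation}\label{data}
\begin{gathered}
\varphi(0)=\varphi_*+\sum_{n=n_0}^{\bar n}\varphi_n,\qquad\varphi_n(x)=\lambda_n^{-1}(\mathcal M_nB_n)(\lambda_n(x-R_n)),\\
B_n=\vartheta(\eps_n^{\frac18}D)\big(A_{*,n}(0)+\cJ_n^*z_n\big).
\end{gathered}
\end{equation}
We also allow the last term $\varphi_{\bar n}$ to be translated by at most $1$.

Each $B_n$ is as in Definition~\ref{d:packet}, and decays rapidly at scale $W_n$. By \eqref{kernel}, for $|t|\leq1$ and all $i,j$,
\begin{equation}\label{datadecay}
|\D^ie^{it\omega(D)}\varphi_n|\lesssim_{i,j}\lambda_n^{i+2}\la x-R_n\ra^{-j}.
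\end{equation}
The function $e^{it\omega(D)}\varphi_*$ is Schwartz.

We call $j$ a \emph{packet shell} if $2^j=R_n$ for some $n_0\leq n\leq\bar n$. We set
\[
\Lambda(x)=\la x\ra^{\frac1K},\qquad\Lambda_j=2^{\frac jK},\qquad d(x)=1+\operatorname{dist}(x,\{0,R_{n_0},\dots,R_{\bar n}\}),
\]
\[
\phi_j=(\tilde\chi_j\varphi)^{[\Lambda_j]},\qquad\psi_n=\vartheta(x/R_n-1)\varphi.
\]
In a packet shell $\Lambda_j=\lambda_n$, and there the rescaling \eqref{scaling} is always centered at $x_0=R_n$.

\begin{proposition}\label{p:chain}
There is $T\in(0,1]$ such that, for all large $n_0$, the solution with data \eqref{data} exists on $[0,T]$. Uniformly in $\bar n$ and $z_n$, it satisfies
\begin{align}
\|\tilde\chi_j\varphi\|_{H^i}&\lesssim\Lambda_j^i,&& i\leq k-1,\label{high}\\
|\D^i\varphi(x)|&\lesssim\Lambda(x)^Cd(x)^{-4},&& i\leq40.\label{decay}
\end{align}
Each $\psi_n^{[\lambda_n]}$, $n_0\leq n\leq\bar n$, is a packet, and so is $\phi_j$ in each packet shell.
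\end{proposition}

For the proof we let $\kappa=k-t/T$, in the original time, and make the bootstrap assumption
\begin{equation}\label{boot}
\sup_j\|\phi_j\|_{\dot H^\kappa}\leq\cB.
\end{equation}
The left side is continuous in time, since for an $H^\infty$ solution these norms tend to $0$ as $j\to\infty$. Interpolation with the conserved mass gives \eqref{high}. Until the end of the section, implicit constants may depend on $\cB$ but not on $T$.

\subsection{Spatial decay}

We will use the primitive of the nonlinearity. By antisymmetry it is
\begin{equation}\label{prim}
N^\flat(\varphi)(x)=\int_{-\infty}^xN(\varphi)=\iint_{x'<x<x''}G\Big(\frac{\varphi(x'')-\varphi(x')}{x''-x'}\Big)dx'dx''.
\end{equation}

\begin{lemma}\label{l:decay}
Under \eqref{boot}, the bound \eqref{decay} holds.
\end{lemma}

\begin{proof}
Fix $x_1$. By \eqref{high} we may assume that $d=d(x_1)$ is large. Let $w=\vartheta((x-x_1)/d)$.

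i) We begin with the local mass,
\[
\frac d{dt}\int w\varphi^2=([w,i\omega(D)]\varphi,\varphi)+\iint\Delta_y(w\varphi)_x\,G\Big(\frac{\Delta_y\varphi}{|y|}\Big)dxdy.
\]
We write
\[
\Delta_y(w\varphi)_x=w\Delta_y\varphi_x+(\Delta_yw)\varphi_x(x+y)+\Delta_y(w'\varphi).
\]
The first term gives $w$ times an exact derivative in $x$, and we integrate by parts. Every term now contains $w'$ or $\Delta_yw/y$. Using \eqref{comm}, \eqref{high}, $|G(z)|\lesssim|z|^3$ and $\|\varphi\|\lesssim1$, we obtain $\int w\varphi^2\lesssim\Lambda(x_1)^Cd^{-1}$. Interpolation with \eqref{high} on a unit interval gives $|\D^i\varphi|\lesssim\Lambda^Cd^{-\frac25}$ for $i\leq60$.

ii) For $a>1$ and $b\in\{2,3,4\}$ we have
\begin{equation}\label{conv}
\int\frac{\ell(x-x')}{\la x-x'\ra^b}\Lambda(x')^Cd(x')^{-a}dx'\lesssim\Lambda(x)^{C'}\big(d(x)^{-a}+d(x)^{-b}\big).
\end{equation}
The first term comes from $|x-x'|\leq d(x)/10$. The second comes from the complement, where we sum dyadically and use $\int_{|x'|\leq r}d^{-a}\lesssim\ell(r)$.

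Suppose that $\varphi$ and its derivatives are $O(\Lambda^Cd^{-a})$ with $a>\frac13$. By \eqref{conv}, $N(\varphi)$ and its derivatives are $O(\Lambda^Cd^{-\min(3a,3)})$. By Duhamel's formula, \eqref{kernel} and \eqref{datadecay}, the same then holds for $\varphi$, with a total loss of four derivatives. Two such steps give $|\D^i\varphi|\lesssim\Lambda^Cd^{-3}$ for $i\leq52$.

iii) It follows that
\begin{equation}\label{primbd}
|\D^iN^\flat(\varphi)|\lesssim\Lambda^Cd^{-2-\min(i,2)},\qquad i\leq50.
\end{equation}
For $i\leq1$ this is \eqref{conv}. For $i\geq2$ we split the integral defining $N(\varphi)(x)$, for $x$ near $x_1$, with the cutoff $w(x')$, where $x'=x+y$. The near part is $O(\Lambda^Cd^{-9})$. In the far part we differentiate with $x'$ fixed, which gains a factor $\Lambda^Cd^{-1}$.

In Duhamel's formula we now write $\D_xN=\D_x^2(wN^\flat)+\D_x^2((1-w)N^\flat)$, and in the second term we move the derivatives to $\Gamma_t$. At $x_1$ both contributions are $O(\Lambda^Cd^{-4})$, by \eqref{primbd} and the far part of \eqref{conv}. So is the contribution of $\Gamma_t^{hi}$.
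\end{proof}

Next we estimate the error made in cutting off a solution,
\[
\mathcal E_\chi(\varphi)=\chi\cF(\varphi)-\cF(\chi\varphi).
\]

\begin{lemma}\label{l:loc}
Let $r=2^j=R_n$, and let $\chi$ be $\tilde\chi_j$ or $\vartheta(x/r-1)$. Let $\mathcal R$ be the $r/100$-neighborhood of $\{0<\chi<1\}$.

a) We have $\|\mathcal E_\chi(\varphi)\|\lesssim r^{-\frac32+\frac CK}$.

b) Suppose that $\Phi_1,\Phi_2\in H^2$ are $O(r^{C/K})$ in $C^2(\R)$ and $O(r^{-1})$ in $C^2(\mathcal R)$. Then, with $v=\Phi_1-\Phi_2$,
\[
\|\mathcal E_\chi(\Phi_1)-\mathcal E_\chi(\Phi_2)\|\lesssim r^{-1+\frac CK}\big(\|v\|+\|v\|_{H^2(|x|\leq4r)}\big).
\]
\end{lemma}

\begin{proof}
Note that $d\gtrsim r$ on $\mathcal R$. The linear part of b) is \eqref{comm}. For the linear part of a), we apply \eqref{comm} to a smooth restriction of $\varphi$ to $\mathcal R$. On the rest of $\varphi$, the kernel of the commutator is $O((r+|x-x'|)^{-2})$ and vanishes unless $x$ or $x'$ lies in $\supp\chi$. Then Minkowski's inequality and \eqref{decay} give the bound.

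In the nonlinear part we split the $y$-integral smoothly at $|y|\approx r/1000$. For small $|y|$, the two integrands cancel unless both $x$ and $x+y$ lie in $\mathcal R$. There each factor is $O(r^{-3})$ in case a), and the two coefficient factors are $O(r^{-1})$ in case b). For large $|y|$ we differentiate with $x'=x+y$ fixed, so that no derivative falls at the far point, and use $\int_{|y|\gtrsim r}|y|^{-3+C/K}dy\lesssim r^{-2+C/K}$.
\end{proof}

By Lemma~\ref{l:loc}a), \eqref{high} and \eqref{datadecay}, the functions $\psi_n^{[\lambda_n]}$, and $\phi_j$ in the packet shells, are packets. For the high frequency condition we use here that $k\gg\delta^{-1}$. In the other shells, $\|\phi_j\|_{H^8}\lesssim2^{-3j}$ by \eqref{decay}.

\subsection{Higher order energy estimates}

It remains to improve \eqref{boot}.

\begin{proof}[Proof of Proposition~\ref{p:chain}]
We choose in turn $\cB$ large, $j_0$ large, $T$ small and $n_0$ large. We write $C_0$ for constants independent of all four.

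For $j\leq j_0$, the equation gives $\|\tilde\chi_j(\varphi-\varphi_*)\|_{H^2}\lesssim_{j_0}T+R_{n_0}^{-1}$. Combining this with the preceding bounds for $j>j_0$, we have $\|\phi_j\|\leq C_0$ and $\|\widehat{\D_x\phi_j}\|_{L^1}\leq\frac12$ for all $j$. Hence
\[
\|\phi_j\|_{H^{\kappa-1/2}}\leq\cB':=C_0\cB^{1-\frac1{2k}}.
\]
Expressing $\chi_j$ in the rescaled variables, we put
\[
u_j=\chi_j\la D\ra^\kappa\phi_j,\qquad Y_j=1+\|\la D\ra^\kappa\phi_j\|_+.
\]
The commutator of $\chi_j$ with $\la D\ra^\kappa$ gains a derivative, and neighboring $\Lambda_j$ are comparable. So, at equal original times,
\begin{equation}\label{neighbors}
\|\phi_j\|_{H^\kappa}\leq C_0\Big(\cB'+\sum_{|i-j|\leq1}\|u_i\|\Big),\qquad Y_j\leq C_0\Big(\cB'+\sum_{|i-j|\leq1}\|u_i\|_+\Big).
\end{equation}

We will find energies $E_j$ with $\frac12\|u_j\|^2\leq E_j\leq2\|u_j\|^2$ such that, in the rescaled time,
\begin{equation}\label{goal}
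\frac d{dt}E_j+\frac1{T\Lambda_j}\|u_j\|_+^2\leq\frac1{T\Lambda_j}\big(\varepsilon Y_j^2+C_0\cB'^2\big),
\end{equation}
with $\varepsilon$ as small as we wish. Granting this, consider
\[
\sup_j\Big(\sup_t\|u_j\|^2+\frac1{T\Lambda_j}\int\|u_j\|_+^2dt\Big),
\]
which is finite since $\varphi\in H^\infty$ and $\|\phi_j\|\leq C_0$. By \eqref{goal} and \eqref{neighbors} it is at most $C_0\cB'^2$. Thus $\|\phi_j\|_{H^\kappa}\leq C_0\cB'\leq\cB/2$, which closes the bootstrap. Since \eqref{decay} bounds the $H^3$ norm in terms of $\bar n$, the solution exists on $[0,T]$ by Theorem~\ref{t:lwp}.

We now prove \eqref{goal}. We drop the index $j$, set $r=2^j$, and work in the rescaled variables.

i) \emph{The equation for $u$.} On a proportional neighborhood of $\supp\chi$ we have $\phi_t=\cF(\phi)+\D_xV(x,\phi)$, where
\[
V(x,z)=\int\Big(\arcsinh\frac{\phi(x')-z}{|x-x'|}-\arcsinh\frac{\varphi^{[\Lambda]}(x')-z}{|x-x'|}\Big)dx'.
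\]
The integrand is supported in $|x-x'|\gtrsim r\Lambda$. We cut $V$ off in $x$ to this neighborhood. By Cauchy-Schwarz, all its derivatives of positive order are then $O(r^{-\frac32})$. The Moser and Kato-Ponce inequalities give
\[
\la D\ra^\kappa\D_xV(x,\phi)=V_z\D_x\la D\ra^\kappa\phi+O_{L^2}(r^{-\frac12}),\qquad\|V_z(x,\phi)\|_0\lesssim r^{-\frac12}.
\]
Terms supported away from $\supp\chi$ are negligible, since the kernel of $\la D\ra^\kappa$ decays rapidly. Let $\mathcal S=S(\phi)+V_z$, which is symmetric. Commuting with $\chi$ by Lemma~\ref{l:ops} and \eqref{comm}, we arrive at
\begin{equation}\label{ueq}
u_t=i\omega(D)u+\mathcal Su_x+\chi\mathcal C(\phi)-\frac1{T\Lambda}\big(\ell(D)u+f_1\big)+f_2.
\end{equation}
Here $f_1=[\chi,\ell(D)]\la D\ra^\kappa\phi$ satisfies $\|f_1\|\leq C_0\cB'$, and $\|f_2\|_-\lesssim r^{-\frac12}Y$. Consequently,
\[
\frac d{dt}\|u\|^2+\frac{3\|u\|_+^2}{2T\Lambda}\leq\mathcal Q+O(r^{-\frac12}Y^2)+\frac{C_0\cB'^2}{T\Lambda},\qquad\mathcal Q=\big(2\chi\mathcal C(\phi)-S(\phi)_xu,u\big).
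\]

By Lemma~\ref{l:ops}, $|\mathcal Q|\lesssim\|\phi\|_\cA^2Y^2$. This proves \eqref{goal} with $E=\|u\|^2$ if $j\leq j_0$, because $T$ is small. It also does so if $j>j_0$ is not a packet shell, because then $\|\phi\|_\cA^2+r^{-\frac12}\ll\Lambda^{-1}$.

ii) \emph{Packet shells.} Here $\Lambda^{-1}=\eps^2/L$, so errors of size $\tO(\eps^{\frac94}Y^2)$ are acceptable, but $\mathcal Q$ itself is not. Let $\phi_\pm$ be the parts of $\phi$ with frequencies within $\eps^{\frac12}$ of $\pm1$. We use \eqref{pk1}, \eqref{pk2} and the symbol bounds in the proof of Lemma~\ref{l:ops}. They show that all terms of $\mathcal Q$ are acceptable, except those coming from $N_3$ in which two inputs are $\phi_\pm$ and the third has frequency $|\eta|\geq10$.

For these terms let $\xi=\xi_1+\xi_2+\eta$. As operators on $\la D\ra^\kappa\phi$ and $u$ respectively, $\mathcal C$ and $S(\phi)_x$ have the symbols
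\[
\frac{iT_3}{2\la\eta\ra^\kappa}\big(\xi\la\xi\ra^\kappa-\eta\la\eta\ra^\kappa-\xi_1\la\xi_1\ra^\kappa-\xi_2\la\xi_2\ra^\kappa\big),\qquad\frac i2(\xi_1+\xi_2)T_3.
\]
Both vanish when $\xi_1+\xi_2=0$. By Lemma~\ref{l:symbol}, they are Lipschitz in $\xi_1,\xi_2$ with constant $O(\ell(\eta))$. Freezing $\xi_1,\xi_2$ at $\pm1$ and commuting with $\chi$, we get
\[
\mathcal Q=\re(\phi_+^2\gamma(D)u,u)+\tO(\eps^{\frac94}Y^2),
\]
where $\gamma$ is supported in $|\eta|\geq10$ and $|\gamma|+\la\eta\ra|\gamma'|\lesssim\ell(\eta)$.

We define
\[
E=\|u\|^2-\re(bu,u),\qquad b(x,\eta)=\frac{\phi_+^2(x)\gamma(\eta)}{i(\omega(\eta)-\omega(\eta+2))}.
\]
The denominator has size $\ell(\eta)$, so $\|b\|_0\lessapprox\eps^2$. Since $\omega(1)=0$, we also have $\|b_t\|_0\lessapprox\eps^{\frac52}$. We differentiate $(bu,u)$ using \eqref{ueq}. The linear flow contributes
\[
([b,i\omega(D)]u,u)=(\phi_+^2\gamma(D)u,u)+\tO(\eps^{\frac52}Y^2),
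\]
which cancels $\mathcal Q$. The term $\mathcal Su_x$ contributes $([b,\mathcal S\D_x]u-\mathcal S_xbu,u)$. By Lemma~\ref{l:ops}, this and all remaining terms are $\tO(\eps^{\frac52}+\eps^2(T\Lambda)^{-1})Y^2$. This proves \eqref{goal}.
\end{proof}

\section{The far field of a packet}\label{s:far}

In this section we compare two of the solutions given by Proposition~\ref{p:chain}. The first, $\varphi$, has the data \eqref{data}. The second, $\tilde\varphi$, has the same data except that $\varphi_{\bar n}$ is translated to the right by
\[
8c_0^2\lambda_{\bar n}^{-3}\eps_{\bar n}^3\|\varphi_{\bar n}\|^{-2}\approx\eps_{\bar n}^2/W_{\bar n}.
\]
Tildes refer to $\tilde\varphi$. We write $A_n$ and $\cK_n$ for the envelope and kinetic energy of $\psi_n^{[\lambda_n]}$, and regard $\cK_n$ as a function of the original time.

\subsection{The center of mass}

We measure the difference between the two solutions at level $n$ by
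\[
\Xi_n(t)=\frac{\tilde X_n-X_n}{8c_0^2\lambda_n^{-3}\eps_n^3},\qquad X_n=\int(x-R_n)\psi_n^2dx.
\]

\begin{lemma}\label{l:center}
Both $\|\psi_n\|^2$ and $\|\tilde\psi_n\|^2$ equal $\|\varphi_n\|^2+O(R_n^{-1.4})$, and
\begin{equation}\label{Xi}
\Xi_n(t)=1_{n=\bar n}+\int_0^t(\tilde\cK_n-\cK_n)dt'+O(\eps_n^{\frac18}).
\end{equation}
\end{lemma}

\begin{proof}
We apply \eqref{cons} to $\psi_n$ with $f=\mathcal E_\chi(\varphi)$. By Lemma~\ref{l:loc}a) and \eqref{decay}, all terms containing $f$ are $O(R_n^{-1.4})$. Each $H_{p+1}$ is multiplied by $\lambda_n^{-3}$ on returning to the original units, and the sum over $p\geq5$ is $\tO(\lambda_n^{-3}\eps_n^5)$. So by \eqref{pk3},
\[
X_n'=c+8c_0^2\lambda_n^{-3}\eps_n^3\big(\cK_n+O(\eps_n^{\frac18})\big),
\]
where $c$ is a translation invariant function of $\psi_n(0)$. By \eqref{datadecay}, $\psi_n(0)$ and $\tilde\psi_n(0)$ agree with $\varphi_n$ or its translate up to $O(R_n^{-10})$. We subtract the two identities and integrate.
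\end{proof}

\subsection{The equation for the lower packets}

For the rest of the section we fix $n_0\leq n<\bar n$ and write
\[
R=R_{n+1},\qquad\eta_*=\lambda_{n+1}^{-4.7},\qquad\err=\lambda_{n+1}^{-4.6}R^{-5}.
\]
We abbreviate $R^{a+C/K}$ by $R^{a+}$. The effect that we wish to isolate has size about $\lambda_{n+1}^{-4.5}R^{-5}$, so errors of size $\err$ will be acceptable. By \eqref{hier}, these include $R^{-5.4}$ and $R_n^C\eta_*R^{-5}\log R$.

Let $\phi=\vartheta(x/R)\varphi$, which contains the background and the packets up to $n$. Let $\psi=\psi_{n+1}$.

\begin{lemma}\label{l:far}
There is a function $\Phi$ with $\Phi(0)=\varphi_*+\sum_{n'\leq n}\varphi_{n'}$ such that
\begin{equation}\label{Phieq}
\Phi_t=\cF(\Phi)-\D_x(U\phi+c\phi^3)+O_{L^2}(\err),
\end{equation}
where
\[
U(t,x)=\frac12\int\frac{\psi^2(t,x')}{|x-x'|^3}dx',\qquad c=10c_5\|\varphi_{n+1}\|^2R^{-5}.
\]
For $0\leq i\leq20$, the difference $\Psi=\Phi-\phi$ satisfies
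\begin{equation}\label{Psi}
|\D^i\Psi|\lesssim\frac{R^{-2+}}{(R+|x|)^2}\quad\text{on }\R,\qquad|\D^{i+1}\Psi|\lesssim\eta_*R^{-5}\log R\quad\text{for }|x|\leq\frac R8.
\end{equation}
\end{lemma}

\begin{proof}
Write $\cI h=\int_0^te^{i(t-t')\omega(D)}\D_xh\,dt'$. The pointwise bounds below also hold for derivatives up to order $30$.

i) \emph{The odd moments of $\psi$ are small.} By \eqref{pk1}, $\int|\psi|^3\lessapprox\lambda_{n+1}^{-4}\eps_{n+1}^2$. By \eqref{prim},
\[
\int N^\flat(\psi)dx=\frac12\iint y\,G\Big(\frac{\Delta_y\psi}{|y|}\Big)dxdy.
\]
We estimate this in the units of packet $n+1$. In the cubic term the three frequencies sum to zero, so one of them is at distance at least $\frac13$ from $\pm1$. By \eqref{pk1} this term is $\tO(\eps_{n+1}^{7/2})$, and the higher terms are $\tO(\eps_{n+1}^4)$. Returning to the original units gives a factor $\lambda_{n+1}^{-3}$. Thus both moments are at most $\eta_*$.

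By \eqref{decay} and \eqref{prim}, $|N^\flat(\psi)|\lesssim R^{0+}\la x-R\ra^{-2}$. Therefore
\[
|(N^\flat(\psi),\zeta)|\lesssim\eta_*(\|\zeta\|_{L^\infty}+R\|\zeta'\|_{L^\infty}).
\]
For $|x|\leq R/2$ we are away from $\supp\psi$, and the bound on $\int|\psi|^3$ gives $|\D^iN^\flat(\psi)|\lesssim\eta_*R^{-2-i}$. We now use \eqref{kernel}, splitting $N^\flat$ as in step iii) of Lemma~\ref{l:decay}, to obtain
\begin{equation}\label{odd1}
|\D^i\cI N(\psi)|\lesssim\eta_*R^{-4-\min(i,1)}\log R,\qquad|x|\leq R/3.
\end{equation}
Moving the linear flow and two derivatives to the test function, we also obtain
\begin{equation}\label{odd2}
|(\cI N(\psi),\zeta)|\lesssim\eta_*R^{-2}
\end{equation}
whenever $\zeta$ is a bump function at scale $R$.

ii) \emph{The definition of $\Phi$.} The function $\varphi-\phi-\psi$ vanishes within $R/8$ of $0$ and of $R$, and is $O(R^{-4+})$ for $|x|\leq R^{10}$. It follows that $E=N(\varphi)-N(\phi+\psi)$ is $O(R^{-6+})$ for $|x|\leq R^5$. Indeed, for $|y|\leq R/16$ all three factors in the integrand are $O(R^{-4+})$, while the integral over $|y|\geq R/16$ supplies a factor $R^{-2+}$. For all $x$ we have $E=O(\Lambda(x)^C)$.

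Since $\phi$ and $\psi$ have separated supports,
\[
N(\phi+\psi)=N(\phi)+N(\psi)+V_\psi(x,\phi)+V_\phi(x,\psi),
\]
where
\[
V_\psi(x,z)=\int G\Big(\frac{\psi(x')-z}{|x-x'|}\Big)-G\Big(\frac{\psi(x')}{|x-x'|}\Big)+G\Big(\frac z{|x-x'|}\Big)dx'.
\]
Here $|V_\psi(x,\phi)|\lesssim R^{-3+}\la x\ra^{-4}$ and $|V_\phi(x,\psi)|\lesssim R^{-3+}\la x-R\ra^{-4}$. We define
\[
\Phi=e^{it\omega(D)}\Phi(0)+\cI\big(N(\phi)+V_\psi(x,\phi)\big).
\]
Then for $|x|\leq2R$,
\begin{equation}\label{split}
\varphi=\Phi+e^{it\omega(D)}\varphi_{n+1}+\cI N(\psi)+\cI V_\phi(x,\psi)+O(R^{-6+}).
\end{equation}

For $|x|\leq R/8$ the second and fourth terms on the right are $O(R^{-6+})$. So \eqref{Psi} follows there from \eqref{odd1}. For $|x|\geq R/8$ we bound $\cI N(\phi)$ by step iii) of Lemma~\ref{l:decay}, applied to $\phi$ with the points $R_{n'}$, $n'>n$, omitted from the definition of $d$. We bound $\cI V_\psi$ by \eqref{kernel}. This completes the proof of \eqref{Psi}.

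iii) \emph{The potential.} We test \eqref{split} against a bump function $\zeta$ at scale $R$ supported in $|x-R|\leq R/4$. The five terms contribute $O(R^{-3+})$, $O(R^{-10})$, $O(\eta_*R^{-2})$, $O(R^{-4+})$ and $O(R^{-5+})$. For the second we use that $\varphi_{n+1}$ has no low frequencies, and for the third we use \eqref{odd2}. Hence
\[
\int\psi(x')|x-x'|^{-p}dx'=O(\eta_*R^{-2-p}),\qquad|x|\leq R/4,\quad3\leq p\leq6.
\]
We expand $G$ in $V_\psi(x,\phi)$. The terms of degree at least $7$ are acceptable. So are the terms linear in $\psi$, by the last bound, and the quintic terms containing $\psi^3$ or $\psi^4$, by i). The two remaining terms are quadratic in $\psi$. With Lemma~\ref{l:center} they give
\[
V_\psi(x,\phi)=-U\phi-c\phi^3+O_{H^1}(\err).
\]

iv) \emph{Replacing $N(\phi)$ by $N(\Phi)$.} Let $[f]_y=(|\Delta_yf|+|\Delta_yf_x|)/|y|$. Then
\[
|\D_x(N(\Phi)-N(\phi))|\lesssim\int([\phi]_y+[\Psi]_y)^2[\Psi]_y\,dy.
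\]
We estimate this in $L^2$ using \eqref{Psi}. The region $|y|\geq R/32$ contributes $R^{-6+}$. The region $|y|\leq R/32$, $|x|\leq R/16$ contributes $R_n^C\eta_*R^{-5}\log R$. In the remaining region all three factors are $O(R^{-4+})$, and the contribution is smaller still. This proves \eqref{Phieq}.
\end{proof}

\subsection{Strain as a gain}

We define
\begin{equation}\label{gdef}
g(\tau)=c_*\Xi_{n+1}(\tau/L_n),\qquad g_*=c_*W_{n+1}^{9.3},\qquad c_*=96c_0^2L_n^{-1}R^{-5}\lambda_{n+1}^{-3}\eps_{n+1}^3.
\end{equation}
By \eqref{Xi} and \eqref{pk1} we have $|g|\leq g_*$. Also $\err\leq R_n^{-1}g_*$.

\begin{proposition}\label{p:gain}
On $0\leq\tau\leq L_n^{\frac12}$ there are functions $A,A^\sharp$ with $A^\sharp(0)=A(0)$ which satisfy \eqref{env} and \eqref{gain} at level $n$, and
\[
\|A-A_n\|_{H^1}+\|A^\sharp-\tilde A_n\|_{H^1}\leq R^{-2}.
\]
\end{proposition}

\begin{proof}
Here $\lambda$ and $L$ refer to level $n$, and $0\leq t\leq L^{-\frac12}$. We apply Lemma~\ref{l:far} to both solutions. The initial value of $\Phi$ and the constant $c$ are the same for both.

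i) \emph{The change of variables.} By Taylor's formula and Lemma~\ref{l:center}, $\D_x^2(\tilde U-U)=O(R^{-6+})$ for $|x|\leq R/4$. The affine part $u_0(t)+u_1(t)x$ of $\tilde U-U$ at $x=0$ satisfies
\[
u_0=O(R^{-4+}),\qquad u_1=-6R^{-5}(\tilde X_{n+1}-X_{n+1})+O(R^{-5.4})=-\tfrac12Lg(Lt)+O(\err).
\]
Using \eqref{decay} and \eqref{Psi}, we get
\[
\tilde\Phi_t=\cF(\tilde\Phi)-\D_x\big((u_0+u_1x)\tilde\Phi\big)-\D_x(U\tilde\phi+c\tilde\phi^3)+O_{L^2}(\err).
\]
We remove the affine velocity by the scaling symmetry. Let
\[
J'=u_1J,\qquad x_0'=u_0+u_1x_0+2\log J,\qquad(t^\sharp)'=J^{-1},
\]
with $J(0)=1$ and $x_0(0)=t^\sharp(0)=0$, and set
\[
\Phi^\sharp(t^\sharp,x)=J^{-1}\tilde\Phi(t,Jx+x_0).
\]
We have $\cF(\Phi^\sharp)=(\cF(\tilde\Phi)+2\log J\,\tilde\Phi_x)(Jx+x_0)$. So the first two terms in the equation for $\tilde\Phi$ become exactly $\cF(\Phi^\sharp)-2Ju_1\Phi^\sharp$.

The quantities $J-1$, $x_0$ and $t^\sharp-t$ are $O(R^{-4+})$, while $U$ and its derivatives are $O(R^{-3+})$. The change of variables therefore alters the other terms only by $O(\err)$. Renaming $t^\sharp$ as $t$, we obtain
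\begin{gather}
\Phi^\sharp_t=\cF(\Phi^\sharp)+Lg\Phi^\sharp-\D_x(U\tilde\phi+c\tilde\phi^3)+O_{L^2}(\err),\label{sharp}\\
\|\Phi-\phi\|_{H^{10}}+\|\Phi^\sharp-\tilde\phi\|_{H^{10}}\leq R^{-3}.\label{close}
\end{gather}
Let $v=\Phi^\sharp-\Phi$, so that $v(0)=0$. By interpolation, $\|\tilde\phi-\phi\|_{H^1}\lesssim R^{-3}+R^{0+}\|v\|^{\frac12}$. Subtracting \eqref{Phieq} from \eqref{sharp} and using Young's inequality, we get
\begin{equation}\label{vfar}
v_t=\cF(\Phi^\sharp)-\cF(\Phi)+Lg\Phi^\sharp+f,\qquad\|f\|\lesssim\err+R^{-\frac14}\|v\|.
\end{equation}

ii) \emph{High frequencies.} Let $\zeta$ be a bump function at scale $R_n$ supported in $|x|\leq10R_n$. We write
\[
\zeta\Phi=\zeta\varphi+\zeta\,\Psi(t,0)+\zeta\,(\Psi-\Psi(t,0)).
\]
After applying $P_{>L\lambda}$, each term is $O(\err)$ in $H^2$. For the first term we use \eqref{high} and $k\delta\gg Kq$, for the second the smoothness of $\zeta$, and for the third \eqref{Psi}. The same argument applies to $\Phi^\sharp$. Thus
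\begin{equation}\label{vhigh}
\|P_{>L\lambda}(\zeta v)\|_{H^2}\lesssim\err,\qquad\|v\|_{H^2(|x|\leq4R_n)}\lesssim\lambda^3\|v\|+\err.
\end{equation}

iii) \emph{The lower packets.} Let $\chi=\vartheta(x/R_n-1)$ and $F(x,y)=\int_0^1G'(\Delta_y(\Phi+\theta v)/|y|)d\theta$. Symmetrizing and integrating by parts, we have
\[
2(\cF(\Phi^\sharp)-\cF(\Phi),v)=-\frac12\iint\frac{\D_xF}{|y|}(\Delta_yv)^2dxdy.
\]
For $|y|\geq1$ we have $|\D_xF|\lesssim|y|^{-2}$. For $|y|\leq1$, $\D_xF$ is bounded by the product of the local suprema of the first and the second derivatives of $\Phi,\Phi^\sharp$. By \eqref{pk1}, \eqref{decay} and \eqref{close}, this product is $O(L_{n'}W_{n'}^2)$ within $R_{n'}/10$ of $R_{n'}$ for $n'\leq n$, and $O(1)$ elsewhere. For $n'<n$ we have $L_{n'}W_{n'}^2\leq L^{\frac14}$. We also have
\[
\int_{|y|\leq1}\|\Delta_yv\|^2\frac{dy}{|y|}\lesssim\|v\|^2\log R+R^{-20}\|v_x\|^2,
\]
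and likewise for $\chi v$. Hence \eqref{vfar} gives
\[
\frac d{dt}\|v\|^2\leq L^{\frac12}\|v\|^2+\lambda^2(\|\chi v\|^2+g_*^2).
\]
Since $L^{\frac12}\ll L$, it follows that
\begin{equation}\label{ext}
\sup_te^{-Lt/2}\|v\|\leq\lambda\Big(\sup_te^{-Lt/2}\|\chi v\|+g_*\Big).
\end{equation}

iv) \emph{Localization.} The functions $(\chi\Phi)^{[\lambda]}$ and $(\chi\Phi^\sharp)^{[\lambda]}$ are packets. This follows from \eqref{Phieq}, \eqref{sharp}, \eqref{close} and Lemma~\ref{l:loc}b) with $\Phi_2=0$. By the same lemma, \eqref{vfar} and \eqref{vhigh},
\[
\|\chi v_t-\cF(\chi\Phi^\sharp)+\cF(\chi\Phi)-Lg\chi\Phi^\sharp\|+\|P_{>L\lambda}(\chi v)\|_{H^2}\leq R_n^{-\frac12}(\|v\|+g_*).
\]
We insert \eqref{ext} and rescale. Since $R_n^{-1/2}$ absorbs all powers $\lambda^C$, we obtain \eqref{diffhyp}. We let $A,A^\sharp$ be the envelopes of these two packets, and conclude by Propositions~\ref{p:packet} and \ref{p:diff} and by \eqref{close}.
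\end{proof}

\section{Non-uniqueness}\label{s:proof}

In this section we prove Theorem~\ref{t:main}. We fix $\varphi_*$, $T$ and a large $n_0$ as in Proposition~\ref{p:chain}, with $L_{n_0}^{-1/2}\leq T/2$.

\subsection{The choice of data}

Fix $\bar n$. For $z=(z_n)$ in the product of the closed balls $\|z_n\|\leq\sigma_n$, let $A_n$ be the envelopes of the solution $\varphi$ with data \eqref{data}. They satisfy \eqref{env} on $[0,L_nT]$, and
\[
\|A_n(0)-A_{*,n}(0)-\cJ_n^*z_n\|\lesssim\eps_n^{\frac18}.
\]
So by Lemma~\ref{l:tune}, the map $z\mapsto(\mathcal G_n(A_n,z_n))_n$ sends this product of balls into itself. By Theorem~\ref{t:lwp} it is a continuous function of $(\cJ_n^*z_n)_n$, which ranges over a compact set. Schauder's theorem provides a fixed point, which we use from now on.

Then \eqref{tuned} holds at every level. By \eqref{Astar}, $\|A_n\|_{L^4}^4=\|\rho_n\|_{L^4}^4+O(L_n^4W_n^{-1})$. So \eqref{pk3} gives
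\begin{equation}\label{quiet}
\cK_n(t)\leq W_n^{-0.9},\qquad0\leq t\leq T.
\end{equation}

\subsection{The cascade}

Let $\tilde\varphi$ be as in Section~\ref{s:far}. By \eqref{Xi} and \eqref{quiet},
\begin{equation}\label{lower}
\Xi_n(t)\geq1_{n=\bar n}+\int_0^t\tilde\cK_n\,dt'-W_n^{-0.8},
\end{equation}
where $\tilde\cK_n\geq0$. We claim that
\begin{equation}\label{claim}
\Xi_n(t)\geq W_n^{-0.6}\qquad\text{for }L_n^{-\frac12}\leq t\leq T,\quad n_0\leq n\leq\bar n.
\end{equation}

For $n=\bar n$ this follows from \eqref{lower}. Suppose that it holds for $n+1$. In \eqref{gdef} we have $\sigma_n^{1/10}g_*=c_*W_{n+1}^{-0.7}$. Since $L_n^{-1}\geq L_{n+1}^{-1/2}$, the bounds \eqref{lower} and \eqref{claim} at level $n+1$ imply \eqref{g}. Further, $R_{n+1}^{-6}\leq g_*\leq R_{n+1}^{-5}$, so $g_*$ lies in the range allowed by Proposition~\ref{p:fire}.

The other hypotheses of that proposition hold for the functions $A,A^\sharp$ of Proposition~\ref{p:gain}, by \eqref{tuned} and \eqref{quiet}. Therefore
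\[
\int_0^{L_n^{-1/2}}\tilde\cK_n\,dt\geq\frac1{2L_n}\int_0^{L_n^{1/2}}\|\D_y\tilde A_n\|^2d\tau\geq\frac14W_n^{-0.51}.
\]
Together with \eqref{lower}, this proves \eqref{claim} at level $n$.

\subsection{Passing to the limit}

We now let $\bar n\to\infty$. In the shell of packet $n$, \eqref{pk1} gives
\[
\|\chi_j\varphi\|_{H^s}\lesssim L_n^C\lambda_n^{s-\frac74},\qquad\|\chi_j\varphi\|_{C^{1,\beta}}\lesssim L_n^C\lambda_n^{\beta-\frac12}.
\]
These bounds are summable in $n$, because $\delta$ is small. In the other shells both norms are $O(2^{-j})$ by \eqref{decay}. On compact sets, $\varphi$ is bounded in $H^{k-1}$ and $\varphi_t$ is bounded. All of this holds for $\tilde\varphi$ as well, uniformly in $\bar n$.

By the Arzel\`a-Ascoli theorem, along a subsequence both families converge in
\[
C([0,T];H^s\cap C^{1,\beta}\cap C^m_{loc}).
\]
This allows us to pass to the limit pointwise in \eqref{SQG}, so the limits $\varphi,\tilde\varphi$ are classical solutions. Interpolating the $L^2$ bounds in each shell with \eqref{decay}, we also have convergence in $L^p$ for some $p<2$. This controls the low frequencies in $H$, so both $M$ and $H$ are conserved.

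The two initial data differ by at most $2\|\varphi_{\bar n}\|_{H^s}\to0$, so the limits have the same datum $\varphi_0$. It is smooth by \eqref{datadecay}. Its distance to $\varphi_*$ in $H^s\cap C^{1,\beta}$ tends to $0$ as $n_0\to\infty$. This gives the density statement, and taking $\varphi_*=0$ gives arbitrarily small data.

Finally, for each fixed $n\geq n_0$, the bound \eqref{claim} passes to the limit. Given $t\in(0,T]$, we choose $n$ with $L_n^{-1/2}\leq t$. Then $\Xi_n(t)>0$, and hence $\varphi(t)\neq\tilde\varphi(t)$. This completes the proof of Theorem~\ref{t:main}. \qed

\end{document}
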